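\documentclass[11pt]{article}
\usepackage[totalwidth=17cm,totalheight=24cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{sublemma}[definition]{Sublemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\CS}{\operatorname{CS}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\dd}{\mathrm{d}}

\title{Convex projective manifolds: mixed volumes and the Gauss--Bonnet formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
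A convex projective manifold is the quotient of a properly convex open subset $\Omega$ of $\R\mathrm{P}^d$ by a group of projective transformations. Each of its cotangent spaces contains a convex body $K$, the polar of $\Omega$, which is well defined up to translation. The volume of $(K-K)/2$ is the density of the Hilbert volume.

The main result is a Gauss--Bonnet formula. On a closed manifold of even dimension, the alternating sum of the mixed volumes of $K$ and $-K$ integrates to a multiple of the Euler characteristic. The Alexandrov--Fenchel inequality then bounds the Hilbert volume from below by the Euler characteristic. The bound is optimal in dimensions $4$, $6$, $10$ and $14$, where equality characterizes hyperbolic manifolds. In the other even dimensions it is optimal up to a factor $\sqrt{2d}$. For the volume of the Thompson metric it is optimal in every even dimension.
\end{abstract}

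\tableofcontents

\section{Introduction}

Two questions lead to this paper. The objects they involve are defined in Section~\ref{sec:def}.

The first one is to know what remains of the Gauss--Bonnet theorem in convex projective geometry. A closed hyperbolic manifold of dimension $d=2m$ has volume $(-1)^m s_d\,\chi/2$, where $s_d$ is the volume of the unit $d$-sphere and $\chi$ is the Euler characteristic. Convex projective manifolds form a much larger class. It contains deformations of hyperbolic manifolds \cite{JM87}, and also manifolds which carry no hyperbolic metric \cite{Ben08,Kap07,LMR22}. Their natural volume is the one of the Hilbert metric, see the survey \cite{Mar14}. This volume is not a topological invariant, so the problem is to find the best lower bound for it in terms of the topology.

For surfaces, a bound proportional to $|\chi|$ is given in \cite{AC20}. The optimal constant comes from the comparison of lengths of \cite{Tho17}, see \cite{BCLS18}. In higher dimension, manifolds admitting a hyperbolic metric are studied in \cite{ABC19}. For the other ones, the comparison between the Hilbert and Blaschke metrics \cite{BH13} gives $|\chi|\leq C_d\Vol$, with a constant obtained by compactness. We do not know of an earlier optimal bound by $\chi$ in dimension greater than two. There is a Gauss--Bonnet formula for Finsler manifolds \cite{BC96}, but it needs a smooth metric, and the Hilbert metric of a closed manifold is smooth only in the hyperbolic case \cite{Ben08}.

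The second question comes from Brunn--Minkowski theory. The mixed volumes $V(K[j],-K[d-j])$ are classical measures of the asymmetry of a convex body $K$, see \cite{RS57,Sch14}. When $K$ is the polar of a convex domain with respect to a variable point, they define projectively invariant densities. For $j=0$ this is the volume of the Funk metric, whose invariance was pointed out and studied by Faifman \cite{Fai24}. A closed convex projective manifold $M$ thus carries $d+1$ volumes $\V_0,\dots,\V_d$, and one can ask how they are related.

Theorem~\ref{thm:GB} concerns both questions. It says that
$$\sum_{j=0}^d(-1)^j\V_j(M)=(-1)^m\frac{s_d}{2}\chi(M).$$
The Hilbert volume is an average of the same numbers $\V_j$, so its comparison with $\chi$ becomes a problem about a single convex body. Theorem~\ref{thm:ineq} gives the resulting inequalities. For instance, every closed convex projective $4$-manifold satisfies
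$$\Vol(M)\geq\frac{4\pi^2}{3}\chi(M),$$
with equality only if it is hyperbolic. This solves the problem of the optimal bound in dimension $4$, and likewise in dimensions $6$, $10$ and $14$. In dimensions $8$, $12$ and $d\geq16$ the formula is proved, but we reach the optimal constant for the Hilbert volume only up to a factor $\sqrt{2d}$. The last remark of the paper explains what is missing.

The tools are classical. We integrate a Chern--Simons form \cite{CS74} on the space of chords of $\Omega$. This is in the spirit of Roussarie's computation of the Godbillon--Vey class of the unit tangent bundle of a hyperbolic surface \cite{GV71}. The Euler characteristic enters through Chern's transgression form \cite{Che44}. The lack of regularity of $\partial\Omega$ is handled with the normal cycle of Wintgen and Z\"ahle \cite{RZ19}.

Section~\ref{sec:def} introduces the volumes $\V_j$, the space of chords and a closed form on it. In Section~\ref{sec:reg} this form is computed on the chords of a smooth convex domain, with no group action. Section~\ref{sec:gen} obtains the formula by approximation, and then the inequalities.

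\section{Definitions}\label{sec:def}

\subsection{Convex projective manifolds}

In the whole paper $d=2m\geq2$ is even. We write $\kappa_d$ for the volume of the unit ball of $\R^d$, so that $d!\,\kappa_d\,s_d=2(2\pi)^d$.

A \emph{proper cone} is a non-empty open convex cone $C\subset\R^{d+1}$ whose closure contains no line. Its set of rays is a properly convex domain $\Omega$. Its dual $C^*$ is the closed cone of linear forms which are non-negative on $C$.

\begin{definition}
A \emph{closed convex projective manifold} is a quotient $M=\Omega/\Gamma$, where $\Gamma$ is a group of linear maps of determinant $\pm1$, preserving $C$ and acting freely, properly discontinuously and cocompactly on $\Omega$. It is \emph{hyperbolic} if $\Omega$ is an ellipsoid.
\end{definition}

The volumes defined below and the Euler characteristic are multiplicative under finite covers. Hence we assume that $\Gamma\subset\mathrm{SL}(d+1,\R)$, so that $M$ is oriented. For the same reason the results extend to closed orbifolds, by Selberg's lemma.

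A \emph{section} is a smooth $\Gamma$-invariant hypersurface $\Sigma\subset C$ which meets each ray of $C$ once, transversally. Sections exist, by a partition of unity on $M$. We fix one and identify it with $\Omega$.

\subsection{Polar bodies and their mixed volumes}

For $x\in\Sigma$, let
\begin{equation}\label{eq:K}
K_x=\{-\alpha|_{T_x\Sigma}\;:\;\alpha\in C^*,\ \alpha(x)=1\}\subset T^*_x\Sigma .
\end{equation}

\begin{lemma}
The set $K_x$ is a convex body with non-empty interior. It depends continuously and $\Gamma$-equivariantly on $x$. A change of section translates $K_x$.
\end{lemma}
\begin{proof}
Restriction to $T_x\Sigma$ is an affine isomorphism from $\{\alpha(x)=1\}$ onto $T_x^*\Sigma$. As $x$ is interior to $C$, the slice $C^*\cap\{\alpha(x)=1\}$ is compact and varies continuously. It has interior points because $C$ is proper. If $x$ is replaced by $e^{g}x$, then $\alpha$ is replaced by $e^{-g}\alpha$, and the covector $\alpha(\dd x)$ by $\alpha(\dd x)+\dd g$.
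\end{proof}

With an affine hyperplane in place of $\Sigma$, \eqref{eq:K} is the polar body $(\Omega-x)^\circ$, whose support function is the Funk norm. The Hilbert norm is the even part of the Funk norm, so its dual unit ball is $(K_x-K_x)/2$.

The volume of a subset of $T_x^*\Sigma$ is a density at $x$, and so is a mixed volume. Mixed volumes are invariant under translations, hence the following numbers do not depend on the section.

\begin{definition}
For $0\leq j\leq d$, the \emph{$j$th mixed volume} of $M$ is
$$\V_j(M)=\frac{1}{\kappa_d}\int_M V(K_x[j],-K_x[d-j]).$$
The \emph{Hilbert volume} of $M$ is
$$\Vol(M)=\frac1{\kappa_d}\int_M\vol\Big(\frac{K_x-K_x}{2}\Big)=2^{-d}\sum_{j=0}^d\binom dj\V_j(M).$$
\end{definition}

This is the Holmes--Thompson volume of the Hilbert metric. The Busemann volume is at least as large, by the Blaschke--Santal\'o inequality, and the two agree in the hyperbolic case. So our lower bounds and their equality cases hold for the Busemann volume too.

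The cone $C$ also carries the Thompson metric, with norm $\max|\alpha(v)|/\alpha(x)$, the maximum being over $\alpha\in C^*\setminus\{0\}$. It induces a Finsler metric on $\Sigma/\Gamma$, whose Holmes--Thompson volume is
$$\Vol_T(\Sigma/\Gamma)=\frac1{\kappa_d}\int_M\vol\big(\conv(K_x\cup-K_x)\big).$$
This last volume depends on the section.

\paragraph{Examples}
If $M$ is hyperbolic and $\Sigma$ is the hyperboloid, then $K_x$ is the unit ball of the hyperbolic metric, and all the volumes above equal the hyperbolic volume.

If $\Omega$ is a simplex, then so is $K_x$, and $\V_j=\binom dj\V_0$. If $\Omega$ is a pyramid over a $(d-1)$-dimensional ball, then so is $K_x$, and slicing gives $\V_j=2\V_0$ for $0<j<d$. In both cases the alternating sum of the $\V_j$ is zero. This agrees with Theorem~\ref{thm:GB}: the manifold is finitely covered by a torus in the first case, and by a product with a circle in the second.

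\subsection{The space of chords}

Let $Y$ be the manifold of the tuples $(x,p,q,\alpha,\beta)$, where $x\in\Sigma$, where $p,q$ are vectors and $\alpha,\beta$ are linear forms on $\R^{d+1}$, such that
\begin{equation}\label{eq:Y}
p+q=x,\qquad \alpha(p)=\beta(q)=0,\qquad \alpha(q)=\beta(p)=1 .
\end{equation}
One should think of $p,q$ as the ends of a chord through $x$, and of $\alpha,\beta$ as support planes at these ends. Note that $p,q$ are independent and that $\alpha(x)=\beta(x)=1$. The group $\Gamma$ acts freely and properly on $Y$.

Let $S\Sigma$ be the oriented bundle of rays of $T\Sigma$, and $SM=S\Sigma/\Gamma$. The class of $p$ in $\R^{d+1}/\R x\simeq T_x\Sigma$ is not zero, and its ray defines an equivariant map
$$\pi:Y\to S\Sigma .$$
Over a point of $S\Sigma$, the vector $p$ ranges over a half-plane, and then $\alpha$ and $\beta$ range over affine spaces. So $Y/\Gamma\to SM$ is a fiber bundle with contractible fibers.

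\subsection{A closed form}

For a connection $\nabla$ with curvature $F$ on a real vector bundle over a manifold $Z$, we write
$$c(\nabla)=\det(\mathrm{Id}+F)=\sum_k c_k(\nabla),$$
with $c_k$ of degree $2k$. The form $c$ is multiplicative under direct sums, and $c_k=0$ if $k$ exceeds the rank. Given two connections, $(1-t)\nabla_0+t\nabla_1$ is a connection over $[0,1]\times Z$. Integrating its form $c_d$ along $[0,1]$ gives a $(2d-1)$-form $\CS(\nabla_0,\nabla_1)$ on $Z$. We use the standard properties \cite{CS74}
$$\dd\CS(\nabla_0,\nabla_1)=c_d(\nabla_1)-c_d(\nabla_0),\qquad \CS(\nabla_0,\nabla_2)\equiv\CS(\nabla_0,\nabla_1)+\CS(\nabla_1,\nabla_2),$$
where $\equiv$ is equality modulo exact forms.

The trivial bundle $Y\times\R^{d+1}$ descends to a flat bundle over $Y/\Gamma$, with connection $\nabla^\flat$. It splits as $P\oplus E$, where
$$P=\R p\oplus\R q,\qquad E=\ker\alpha\cap\ker\beta .$$
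Let $\nabla^P$ and $\nabla^E$ be the projections of $\nabla^\flat$ on the two factors. Let $\nabla^0$ be the connection on $P$ for which $p$ and $q$ are parallel. We define on $Y/\Gamma$
$$\Theta=\CS(\nabla^0\oplus\nabla^E,\ \nabla^P\oplus\nabla^E),$$
and we use the same letter for its lift to $Y$.

\begin{lemma}\label{lem:theta}
The following holds on $Y/\Gamma$.
\begin{enumerate}[nolistsep,label={\bf(\roman*)}]
\item $c(\nabla^P)\,c(\nabla^E)=1$.
\item $\Theta$ is closed.
\item $\Theta\equiv\CS(\nabla^0\oplus\nabla^E,\nabla^\flat)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\nabla^\flat=\nabla+\Phi$, where $\nabla=\nabla^P\oplus\nabla^E$ and the $1$-form $\Phi$ exchanges $P$ and $E$. The diagonal and off-diagonal parts of the flatness equation say that $\nabla$ has curvature $-\Phi^2$ and that $\dd^\nabla\Phi=0$. Hence the connection $\nabla+t\Phi$ over $[0,1]\times Y/\Gamma$ has curvature $\mathbf F=\dd t\wedge\Phi+(t^2-1)\Phi^2$, and
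$$\tr\mathbf F^k=(t^2-1)^k\tr\Phi^{2k}+k(t^2-1)^{k-1}\,\dd t\wedge\tr\Phi^{2k-1}.$$
The trace of an even power of a matrix of $1$-forms is zero. An odd power of $\Phi$ is off-diagonal, so its trace is zero too. By Newton's identities $\det(\mathrm{Id}+\mathbf F)=1$.

At $t=0$ this is {\bf(i)}. It also gives $\CS(\nabla,\nabla^\flat)=0$, hence {\bf(iii)}. Finally
$$\dd\Theta=c_d(\nabla)-c_d(\nabla^0\oplus\nabla^E)=-c_d(\nabla^E),$$
and this vanishes because $E$ has rank $d-1$.
\end{proof}

\section{$C^\infty_+$ case}\label{sec:reg}

In this section $C'$ is a proper cone whose domain $\Omega'$ is relatively compact in $\Omega$, with smooth boundary and positive definite second fundamental form. We call such a cone $C^\infty_+$. It is not invariant under $\Gamma$. For $x\in\Sigma\cap C'$, we define $K'_x$ by \eqref{eq:K} with $C'$ in place of $C$. It is a translate of a polar of $\Omega'$, so it is also smooth and positively curved.

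\subsection{The manifold of chords}

Let
$$U(C')=\{(x,p,q,\alpha,\beta)\in Y\;:\;p,q\in\partial C',\ \alpha,\beta\in C'^*\}.$$
A point of $\Omega'$ and a direction determine a chord of $\Omega'$ and the support planes at its ends. So $U(C')$ is the image of a smooth section of $\pi$ over $\Omega'$, and we orient it by $\pi$. On $U(C')$ we consider the $1$-forms
$$a=\alpha(\dd x),\qquad b=\beta(\dd x).$$
Their values are covectors at $x$.

\begin{lemma}\label{lem:ab}
On $U(C')$:
\begin{enumerate}[nolistsep,label={\bf(\roman*)}]
\item over a ray $u$ at $x$, the covector $-a$ is the point of $K'_x$ with outer normal $u$, and $b$ is the point of $-K'_x$ with outer normal $u$;
\item $\nabla^Pp=b\otimes p$ and $\nabla^Pq=a\otimes q$.
\end{enumerate}
\end{lemma}
\begin{proof}
The ray $u$ is spanned by a tangent vector $v=p-\lambda x=(1-\lambda)x-q$. For $\eta\in C'^*$ with $\eta(x)=1$ we have
$$-\eta(v)=\lambda-\eta(p),\qquad \eta(v)=1-\lambda-\eta(q).$$
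The first expression is maximal for $\eta=\alpha$ and the second for $\eta=\beta$. This proves {\bf(i)}.

By \eqref{eq:Y}, $\nabla^Pp=\beta(\dd p)\,p+\alpha(\dd p)\,q$ and $\nabla^Pq=\beta(\dd q)\,p+\alpha(\dd q)\,q$. As $\alpha$ supports $C'$ at $p$, we have $\alpha(\dd p)=0$, and in the same way $\beta(\dd q)=0$. Since $\dd x=\dd p+\dd q$, it follows that $\beta(\dd p)=b$ and $\alpha(\dd q)=a$.
\end{proof}

\subsection{Integration along the fibers}

From now on, $\pm$ denotes a sign which depends only on $d$ and on the orientation conventions.

\begin{proposition}\label{prop:fiber}
For every smooth function $f$ with compact support in $\Omega'$,
$$\int_{U(C')}f(x)\,\Theta=\pm\, d!\int_{\Sigma}f(x)\sum_{j=0}^d(-1)^jV(K'_x[j],-K'_x[d-j]).$$
\end{proposition}
\begin{proof}
Let $h_k(A,B)=\sum_{i=0}^kA^iB^{k-i}$. By Lemma~\ref{lem:ab}, $c(\nabla^P)=(1+\dd a)(1+\dd b)$ on $U(C')$. Then Lemma~\ref{lem:theta} gives
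$$c_k(\nabla^E)=(-1)^kh_k(\dd a,\dd b).$$
The connection over $[0,1]\times U(C')$ which defines $\Theta$ has total form $(1+\dd(ta))(1+\dd(tb))\,c(\nabla^E)$. Its part of degree $2d$ is
$$c_{d-1}(\nabla^E)\wedge\dd\big(t(a+b)\big)+c_{d-2}(\nabla^E)\wedge\dd(ta)\wedge\dd(tb).$$
Integrating in $t$, and using that $d$ is even,
\begin{equation}\label{eq:thetaU}
\Theta=-(a+b)\wedge h_{d-1}(\dd a,\dd b)+\tfrac12\,(a\wedge\dd b+b\wedge\dd a)\wedge h_{d-2}(\dd a,\dd b).
\end{equation}
Each monomial in \eqref{eq:thetaU} has $d$ factors, of which exactly one is not differentiated. Suppose that $j$ factors come from $a$ and $d-j$ from $b$. By Lemma~\ref{lem:ab} and Sublemma~\ref{sub:mixed}, the integral of the monomial along the fiber over $x$ is
$$\pm\, d!\,(-1)^jV(K'_x[j],-K'_x[d-j]),$$
whichever factor is not differentiated. So the monomials can be collected as in a commutative polynomial, and the result follows from the identity
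$$(A+B)\,h_{d-1}(A,B)-AB\,h_{d-2}(A,B)=h_d(A,B).\qedhere$$
\end{proof}

\begin{sublemma}\label{sub:mixed}
Let $L_1(x),\dots,L_d(x)\subset T_x^*\Sigma$ be smooth families of smooth positively curved convex bodies. Let $\lambda_i$ be the $1$-form on $S\Sigma$ whose value at $(x,u)$ is the point of $L_i(x)$ with outer normal $u$. The integral of $\lambda_1\wedge\dd\lambda_2\wedge\dots\wedge\dd\lambda_d$ along the fiber over $x$ is $\pm\, d!\,V(L_1(x),\dots,L_d(x))$.
\end{sublemma}
\begin{proof}
Take local coordinates, and represent rays by Euclidean unit vectors $u$. If $H_i(x,u)$ is the support function of $L_i(x)$, then $\lambda_i=\sum_k(\partial H_i/\partial u_k)\,\dd x_k$. Each of the $d$ factors contains at least one $\dd x_k$, so the terms of $\dd\lambda_i$ with two of them do not contribute. Hence $\dd\lambda_i$ can be replaced by $\sum_{k,l}(B_i)_{kl}\,\dd u_l\wedge\dd x_k$, where $B_i$ is the Hessian of $H_i$ in $u$.

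At a given point, rotate the coordinates so that $u=e_1$. Since $B_iu=0$, only the component $H_1\,\dd x_1$ of $\lambda_1$ contributes. The product is then
$$\pm(d-1)!\,H_1\,D(B_2,\dots,B_d)\,\dd u\wedge\dd x,$$
where $D$ is the mixed discriminant on $u^\perp$, and $\dd u$, $\dd x$ are the volume forms of the sphere and of the chart. We conclude with the formula $V(L_1,\dots,L_d)=\frac1d\int H_1\,D(B_2,\dots,B_d)\,\dd u$, see \cite[Section~5.3]{Sch14}.
\end{proof}

\section{General case}\label{sec:gen}

\subsection{The cycle of chords}

Fix an affine chart containing $\overline\Omega$. We say that a sequence of $C^\infty_+$ cones $C_k$ \emph{approximates} $C$ if their domains converge to $\Omega$ in the Hausdorff metric of this chart. Such sequences exist \cite[Section~3.4]{Sch14}. A form on $Y$ is called \emph{admissible} if it is smooth and its support lies over a compact subset of $\Sigma$.

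\begin{lemma}\label{lem:cycle}
For every admissible $(2d-1)$-form $\eta$, the limit
$$U(\eta)=\lim_{k\to\infty}\int_{U(C_k)}\eta$$
exists and does not depend on the approximating sequence. The functional $U$ is $\Gamma$-invariant, and $U(\dd\xi)=0$ for every admissible $\xi$.
\end{lemma}
\begin{proof}
Over a compact subset of $\Sigma$, and for large $k$, the manifolds $U(C_k)$ stay in a fixed compact subset of $Y$. Indeed $p,q\in\overline C$ have bounded sum. Also $\alpha,\beta$ take the value $1$ at $x$ and are non-negative on a neighborhood of $x$ of fixed size. So we can suppose that $\eta$ has compact support.

Let $\F$ be the manifold of the pairs of rays $(\R_+p,\R_+\alpha)$ with $\alpha(p)=0$. Fix a Euclidean norm on $\R^{d+1}$. The map
$$Y\to\F\times\F\times\R,\qquad (x,p,q,\alpha,\beta)\mapsto\big((\R_+p,\R_+\alpha),\ (\R_+q,\R_+\beta),\ \log(|p|/|q|)\big)$$
is a diffeomorphism onto an open set. To invert it, note that the image determines $(p,q)$ up to a common factor, which is fixed by the condition $p+q\in\Sigma$, and then \eqref{eq:Y} normalizes $\alpha$ and $\beta$.

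In this open set, $U(C_k)$ is the trace of $N_k\times N_k\times\R$, where $N_k\subset\F$ is the set of pairs formed by a boundary point and its support plane. The product orientation agrees with that of $U(C_k)$ up to a sign independent of $k$, because the set of $C^\infty_+$ domains in $\Omega$ is connected. Over the affine chart, $\F$ is identified with $\R^d\times S^{d-1}$, and $N_k$ with the unit normal bundle of the domain of $C_k$. By Sublemma~\ref{sub:normal}, the $N_k$ have Lipschitz parametrizations with bounded constants, which converge uniformly to a map depending only on $\Omega$. The pull-backs of a smooth form by such a sequence of maps converge weakly \cite[4.1.14]{Fed69}. This proves the first assertion.

For $\gamma\in\Gamma$ we have $\gamma\,U(C_k)=U(\gamma C_k)$, with the same orientation, and $\gamma C_k$ also approximates $C$. So $U$ is invariant. The last assertion is Stokes' formula on $U(C_k)$.
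\end{proof}

\begin{sublemma}\label{sub:normal}
Let $L_k\subset\R^d$ be convex bodies converging to $L$. The unit normal bundles of the $L_k$ have parametrizations $S^{d-1}\to\R^d\times S^{d-1}$, with bounded Lipschitz constants, which converge uniformly to a map depending only on $L$.
\end{sublemma}
\begin{proof}
Put the origin in $L$, and let $B$ be the unit ball. For large $k$ the body $L_k+B$ lies between two fixed balls centered at the origin. So the radial parametrizations of the boundaries $\partial(L_k+B)$ are uniformly Lipschitz, and they converge uniformly to that of $\partial(L+B)$. Compose them with $y\mapsto(P_k(y),y-P_k(y))$, where $P_k$ is the nearest point map onto $L_k$. The maps $P_k$ are $1$-Lipschitz and converge locally uniformly to the nearest point map onto $L$.
\end{proof}

We now fix a smooth function $f$ with compact support on $\Sigma$, such that $\sum_{\gamma\in\Gamma}f\circ\gamma=1$.

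\begin{lemma}\label{lem:section}
For every smooth section $s$ of $Y/\Gamma\to SM$,
$$U(f\Theta)=\int_{SM}s^*\Theta .$$
\end{lemma}
\begin{proof}
The fibers of $Y/\Gamma\to SM$ are contractible and $\Theta$ is closed. So $\Theta=\pi^*s^*\Theta+\dd\xi$ for a $\Gamma$-invariant form $\xi$ on $Y$. Each $U(C_k)$ is a section of $\pi$, hence $U(f\,\pi^*s^*\Theta)=\int_{SM}s^*\Theta$. By Lemma~\ref{lem:cycle},
$$U(f\,\dd\xi)=-U(\dd f\wedge\xi)=-\sum_\gamma U\big((f\circ\gamma)\,\dd f\wedge\xi\big)=-\sum_\gamma U\big(f\,\dd(f\circ\gamma^{-1})\wedge\xi\big)=0,$$
where the sums have finitely many non-zero terms.
\end{proof}

\subsection{Gauss--Bonnet formula}

\begin{lemma}\label{lem:euler}
There is a smooth section $s$ of $Y/\Gamma\to SM$ such that
$$\int_{SM}s^*\Theta=\pm(2\pi)^d\chi(M).$$
\end{lemma}
\begin{proof}
On the flat bundle $(\Sigma\times\R^{d+1})/\Gamma$ over $M$, choose a Euclidean metric for which $x$ is a unit vector. Then $T=x^\perp$ is isomorphic to $TM$, and $SM$ is its unit sphere bundle. For a unit vector $u\in T_x$, we define $s(x,u)$ by
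$$p=\frac{x+u}2,\qquad q=\frac{x-u}2,\qquad\alpha=\langle x-u,\cdot\rangle,\qquad\beta=\langle x+u,\cdot\rangle .$$
Along $s$ we have $P=\R x\oplus\R u$, the connection $\nabla^0$ makes $x$ and $u$ parallel, and $E$ is the orthogonal complement of $u$ in $T$.

Let $\nabla^T$ be a metric connection on $T$ over $M$, pulled back to $SM$, and let $D^E$ be its projection on $E$. Let $D$ be the metric connection on $T=\R u\oplus E$ which makes $u$ parallel and equals $D^E$ on $E$. Denoting by $\dd$ the trivial connection on $\R x$, we have $\dd\oplus D=\nabla^0\oplus D^E$. By Lemma~\ref{lem:theta},
$$s^*\Theta\equiv\CS(\nabla^0\oplus\nabla^E,\nabla^0\oplus D^E)+\CS(\dd\oplus D,\dd\oplus\nabla^T)+\CS(\dd\oplus\nabla^T,\nabla^\flat).$$
The first term is zero because $E$ has rank $d-1$. The third one is the pull-back of a form of degree $2d-1>d$ on $M$, so it is zero too. The second one is $-\CS(\nabla^T,D)$.

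The connection $(1-t)\nabla^T+tD$ over $[0,1]\times SM$ is metric and has rank $d$. So its form $c_d$ is the square of its Pfaffian form $\mathbf e$. Let $e$ be the Pfaffian form of $\nabla^T$. It comes from $M$, so $e\wedge e=0$. As $\mathbf e$ is closed, we can write $\mathbf e=e+\dd\zeta$, where $\zeta$ is obtained by integrating $\mathbf e$ from $0$ to $t$. The form $\zeta$ vanishes at $t=0$, and at $t=1$ it is Chern's transgression form $\Pi$. Since $D$ has a parallel section, its Pfaffian is zero, so $\dd\Pi=-e$. Stokes' formula gives
$$\int_{SM}\CS(\nabla^T,D)=\int_{[0,1]\times SM}\dd\big(\zeta\wedge(2e+\dd\zeta)\big)=\int_{SM}\Pi\wedge(2e+\dd\Pi)=\int_{SM}\Pi\wedge e .$$
By \cite{Che44}, the integral of $\Pi$ on each fiber is $\pm(2\pi)^m$, and $\int_Me=\pm(2\pi)^m\chi(M)$.
\end{proof}

\begin{theorem}[Gauss--Bonnet formula]\label{thm:GB}
Every closed convex projective manifold $M$ of dimension $d=2m$ satisfies
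$$\sum_{j=0}^d(-1)^j\,\V_j(M)=(-1)^m\,\frac{s_d}{2}\,\chi(M).$$
\end{theorem}
\begin{proof}
Let $C_k$ approximate $C$. The polar bodies defined by $C_k$ converge to $K_x$, uniformly for $x$ in the support of $f$. By Proposition~\ref{prop:fiber} and the continuity of mixed volumes,
$$U(f\Theta)=\pm\, d!\,\kappa_d\sum_{j=0}^d(-1)^j\V_j(M).$$
By Lemmas~\ref{lem:section} and~\ref{lem:euler}, this number is $\pm(2\pi)^d\chi(M)$. As $(2\pi)^d/(d!\,\kappa_d)=s_d/2$, the formula holds up to a sign which depends only on $d$. Closed hyperbolic manifolds exist in every dimension \cite{Bor63}. For them the left-hand side is the hyperbolic volume and $(-1)^m\chi>0$, which fixes the sign.
\end{proof}

\subsection{Volume inequalities}

Let $K\subset\R^d$ be a convex body with non-empty interior. We write
$$v_j=V(K[j],-K[d-j]),\qquad A(K)=\sum_{j=0}^d(-1)^jv_j,\qquad H(K)=\vol\Big(\frac{K-K}2\Big)=2^{-d}\sum_{j=0}^d\binom djv_j .$$
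We need three classical facts, for which we refer to \cite[Chapters~7 and~10]{Sch14}.
\begin{itemize}[nolistsep]
\item \emph{Alexandrov--Fenchel inequality:} the ratios $r_j=v_j/v_{j-1}$ are non-increasing. As $v_j=v_{d-j}$, it follows that $\delta_j=v_j-v_{j-1}\geq0$ for $1\leq j\leq m$.
\item \emph{Equality case of Minkowski's first inequality:} $\delta_1=0$ if and only if $K$ is centrally symmetric. In this case all the $v_j$ are equal.
\item \emph{Rogers--Shephard inequality} \cite{RS57}: $\sum_j\binom djv_j\leq\binom{2d}dv_0$.
\end{itemize}

\begin{lemma}\label{lem:convex}
The following holds.
\begin{enumerate}[nolistsep,label={\bf(\roman*)}]
\item $|A(K)|\leq v_m$, with equality if and only if $K$ is centrally symmetric.
\item $v_m\leq\vol(\conv(K\cup-K))$ and $v_m\leq\sqrt{2d}\,H(K)$.
\item If $d\in\{2,4,6,10,14\}$, then $A(K)\leq H(K)$, with equality if and only if $K$ is centrally symmetric.
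\end{enumerate}
\end{lemma}
\begin{proof}
Let $N_i=\sum_{j=0}^i\binom dj$, and $\pi_i=2^{-d}\sum_{j=i}^{d-i}\binom dj=1-2^{1-d}N_{i-1}$ for $1\leq i\leq m$. As $v_j$ is the sum of $v_0$ and of the $\delta_i$ with $i\leq\min(j,d-j)$,
\begin{equation}\label{eq:delta}
A(K)=v_0+\sum_{i=1}^m(-1)^i\delta_i,\qquad H(K)=v_0+\sum_{i=1}^m\pi_i\delta_i,\qquad v_m=v_0+\sum_{i=1}^m\delta_i .
\end{equation}
So $v_m-A(K)\geq2\delta_1$ and $v_m+A(K)\geq2v_0>0$, which proves {\bf(i)}. The first inequality of {\bf(ii)} is the monotonicity of mixed volumes. The second one follows from $H(K)\geq2^{-d}\binom dmv_m$ and $\binom{2m}m\geq4^m/(2\sqrt m)$.

We prove {\bf(iii)}. By \eqref{eq:delta},
\begin{equation}\label{eq:diff}
H(K)-A(K)=\sum_{i\ \mathrm{odd}}(1+\pi_i)\,\delta_i-\sum_{i\ \mathrm{even}}(1-\pi_i)\,\delta_i .
\end{equation}
For $2\leq i\leq m$, the inequality $r_{i-1}\geq r_i$ gives
$$\delta_i=r_i\,v_{i-1}\Big(1-\frac1{r_i}\Big)\leq r_i\,v_{i-1}\Big(1-\frac1{r_{i-1}}\Big)=r_i\,\delta_{i-1}.$$
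Suppose that, for every even $i$ with $2\leq i\leq m$,
\begin{equation}\label{eq:rho}
r_i<\rho_i:=\frac{1+\pi_{i-1}}{1-\pi_i}=\frac{2^d-N_{i-2}}{N_{i-1}} .
\end{equation}
Then each even term of \eqref{eq:diff} is dominated by the odd term before it, and $H(K)-A(K)$ is at least a positive multiple of $\delta_1$. So it is enough to check \eqref{eq:rho}. For $d=2$ there is nothing to check.

If $r_i\geq\rho\geq1$, then $r_1,\dots,r_i$ are all at least $\rho$, so $v_j\geq\rho^{\min(j,\,d-j,\,i)}v_0$ for every $j$. For $d=4$ we have $\rho_2=3$, and $r_2\geq3$ would give
$$\sum_j\binom4jv_j\geq(2+8\cdot3+6\cdot9)\,v_0=80\,v_0>\binom84v_0,$$
against the Rogers--Shephard inequality. In the other dimensions, the terms with $i\leq j\leq d-i$ already give the contradiction. Indeed their sum is at least $\rho^i(2^d-2N_{i-1})\,v_0$, and this exceeds $\binom{2d}dv_0$ for the values $\rho\leq\rho_i$ in the following table.
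$$\begin{array}{c|c|c|c|c|c}
d&i&\rho_i&\rho&2^d-2N_{i-1}&\binom{2d}{d}\\\hline
6&2&63/7&9&50&924\\
10&2&1023/11&93&1002&184\,756\\
10&4&968/176&5.5&672&184\,756\\
14&2&16383/15&1092&16354&40\,116\,600\\
14&4&16278/470&34&15444&40\,116\,600\\
14&6&14913/3473&4.2&9438&40\,116\,600
\end{array}$$
\end{proof}

\begin{theorem}\label{thm:ineq}
Let $M$ be a closed convex projective manifold of dimension $d=2m$.
\begin{enumerate}[label={\bf(\roman*)}]
\item If $d\in\{2,4,6,10,14\}$, then
$$\Vol(M)\geq(-1)^m\frac{s_d}2\chi(M),$$
with equality if and only if $M$ is hyperbolic.
\item In every even dimension,
$$\Vol(M)\geq\frac1{\sqrt{2d}}\,\frac{s_d}2\,|\chi(M)| .$$
\item In every even dimension, and for every section $\Sigma$,
$$\Vol_T(\Sigma/\Gamma)\geq\V_m(M)\geq\frac{s_d}2\,|\chi(M)| .$$
The second inequality is an equality if and only if $M$ is hyperbolic. Both are equalities if moreover $\Sigma$ is the hyperboloid.
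\end{enumerate}
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:convex} to each $K_x$, integrate over $M$, and use Theorem~\ref{thm:GB}. The integrands are continuous. So equality in {\bf(i)}, or in the second inequality of {\bf(iii)}, forces every $K_x$ to be centrally symmetric, and Sublemma~\ref{sub:ellipsoid} applies. The converse was seen in the examples of Section~\ref{sec:def}.
\end{proof}

\begin{sublemma}\label{sub:ellipsoid}
If $K_x$ is centrally symmetric for every $x$, then $\Omega$ is an ellipsoid.
\end{sublemma}
\begin{proof}
Let $\eta$ be the center of $C^*\cap\{\alpha(x)=1\}$. The linear involution which fixes $\eta$ and equals $-\mathrm{Id}$ on the annihilator of $x$ preserves $C^*$. Its transpose $\sigma_x$ preserves $C$, fixes $x$, and equals $-\mathrm{Id}$ on $\ker\eta$. So $\sigma_x$ has determinant $1$, and its differential at $x$ on $\Omega$ is $-\mathrm{Id}$.

By the theorem of Cheng and Yau, there is a unique complete hyperbolic affine sphere of mean curvature $-1$ asymptotic to $\partial C$, see \cite{Lof10}. It is invariant under $\sigma_x$, and so is its cubic form. Hence this form equals its opposite at $x$. As $x$ is arbitrary, the cubic form vanishes identically, and the affine sphere is a quadric by the theorem of Pick and Berwald \cite{NS94}.
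\end{proof}

We finish with the two lowest dimensions. For a surface, Theorem~\ref{thm:GB} reads $2\V_0-\V_1=-2\pi\chi$. So the Funk area $\V_0$ and the Hilbert area determine each other:
$$3\V_0(M)-2\Vol(M)=-2\pi\chi(M).$$
For $d=4$, the formula is $2\V_0-2\V_1+\V_2=\frac{4\pi^2}3\chi$, and \eqref{eq:diff} expresses the defect in the inequality:
$$\Vol(M)-\frac{4\pi^2}3\chi(M)=\frac{15}8(\V_1-\V_0)-\frac58(\V_2-\V_1).$$
For example, the manifold constructed in \cite{LMR22} has Euler characteristic $12$ and carries no hyperbolic metric. Every convex projective structure on it has Hilbert volume greater than $16\pi^2$.

\paragraph{Remark on the remaining dimensions}
We do not know whether Theorem~\ref{thm:ineq}~{\bf(i)} holds for $d=8$, $d=12$ or $d\geq16$. The two inequalities used in Lemma~\ref{lem:convex} cannot decide this. For $d=8$, the sequence $v_j=3^{\min(j,8-j)}$ satisfies both of them, yet its alternating sum is $41$ and its binomial average is $9248/256<37$.

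It would be enough to know that every convex body satisfies
$$j\,v_j\leq(d-j+1)\,v_{j-1}\qquad\text{for }1\leq j\leq m,$$
an inequality which is an equality for the simplex. Indeed, the log-concavity of the binomial coefficients gives $\frac{d-i+1}{i}N_{i-1}<N_i$, and $N_i\leq2^d-N_{i-2}$ for $i\leq m$, so \eqref{eq:rho} would follow. For $j=1$ the inequality comes from the inclusion $-K\subset dK$, valid when the centroid of $K$ is the origin. We have no proof for the other values of $j$.

\end{document}
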